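\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hgt}{\mathrm{ht}}
\theoremstyle{plain}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\title{Convex projective Dehn filling in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every cusped arithmetic hyperbolic manifold of dimension $n\geq3$ has a finite cover in which some cusps can be Dehn filled so as to give a convex projective manifold. The hyperbolic and the convex projective structures are joined by an analytic path of projective cone-manifolds.
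\end{abstract}

\maketitle

\section{Introduction}

Thurston's Dehn filling theorem deforms the hyperbolic structure of a cusped $3$-manifold until a curve in the cusp can be killed. In dimension $n\geq4$ no such deformation exists within hyperbolic geometry \cite{GR}. There is more room among \emph{convex projective manifolds}, the quotients of properly convex domains of $\R\mathbb P^n$ by discrete groups acting freely.

Choi, Lee and Marquis \cite{CLM} found convex projective Dehn fillings of certain hyperbolic Coxeter orbifolds of dimension $4\leq n\leq7$. Lee, Marquis and Riolo \cite{LMR} then filled an explicit $4$-manifold through a path of cone-manifolds, and asked which fillings of cusped hyperbolic manifolds of dimension $n\geq 4$ are convex projective. To our knowledge, all the examples obtained so far come from Coxeter polytopes of finite volume. These do not exist in high dimension \cite{P}.

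We show that neither reflections nor a small dimension are needed.

\begin{theointro}\label{thm:main}
Let $M_0$ be a cusped arithmetic hyperbolic manifold of dimension $n\geq3$, and let $\gamma$ be a closed geodesic in one of its cusp sections. There is a convex projective $n$-manifold $X$, containing a non-empty finite union $\Sigma$ of disjoint totally geodesic $(n-2)$-tori, such that:
\begin{enumerate}
\item The complement $M=X\smallsetminus\Sigma$ is homeomorphic to a finite cover of $M_0$. Thus $X$ is obtained by Dehn filling some cusps of the hyperbolic manifold $M$.
\item One of the filling curves is parallel to a lift of $\gamma$.
\item An analytic path $\theta\mapsto\sigma_\theta$ of projective cone-manifold structures on $X$, with cone angle $\theta\in(0,2\pi]$ along $\Sigma$, goes from the hyperbolic structure $\sigma_0$ of $M$ to the convex projective structure $\sigma_{2\pi}$ of $X$.
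\item For every integer $k\geq1$, the structure $\sigma_{2\pi/k}$ is that of a convex projective orbifold.
\end{enumerate}
\end{theointro}

\subsection*{Cone-manifolds and Dehn filling}
We use projective cone-manifolds in the sense of \cite[Section 2.1]{LMR}: the holonomy of a meridian of $\Sigma$ is a projective rotation of angle $\theta$. The path is \emph{analytic} in that the holonomies $\pi_1M\to\mathrm{PGL}_{n+1}\R$ can be chosen to depend analytically on $\theta\in[0,2\pi]$. Letting $k\to\infty$ in (4) gives the following.

\begin{corintro}
For $n\geq3$, every non-uniform arithmetic lattice of $\mathrm{SO}(n,1)$ has a finite-index subgroup whose inclusion in $\mathrm{PGL}_{n+1}\R$ is a limit of non-faithful representations with discrete image, each preserving a properly convex domain.
\end{corintro}

\subsection*{New features of the result}
For $n\geq8$ we know of no earlier convex projective Dehn filling of a cusp of a finite-volume hyperbolic manifold. Theorem \ref{thm:main} applies in every dimension, to every arithmetic commensurability class, and to every rational direction in a cusp.

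The classical way to deform in all dimensions is bending along totally geodesic hypersurfaces \cite{JM}. Ballas and Marquis \cite{BM} and Bobb \cite{B} used it to produce generalised cusps, and branched versions appear in \cite{BS,K,Mo}. Bending alone does not fill a cusp. The walls that enter the cusp all pass through its ideal point, so the deformed cusp group still fixes a point and a hyperplane through it, with the same character. The group of a tube with small cone angle does not. Our deformation is a branched bending only outside the cusps to be filled, and its walls do not extend across them.

\subsection*{What remains open}
Our manifold $X$ is not closed, unlike those of \cite{CLM,LMR} in dimension at most $6$. Each unfilled cusp either keeps its hyperbolic holonomy or is bent along mutually orthogonal hypersurfaces, and we do not claim that $X$ has finite volume. Moreover, the cover $M$ depends on the slope. We do not know whether all the cusps can be filled in high dimension.

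\subsection*{On the proof}
The basic object is a way for $2^r$ chambers to meet, at angles that need not be right, so that bending is exactly integrable. It comes from Moreau's decomposition \cite{Mor}. For $r=2$ it is the quadrilateral with two opposite right angles of discrete Egorov geometry \cite{AKV}. Out of these local models we write down a periodic system of walls below a horosphere, along which a translation is bent into a rotation.

The main difficulty is to extend these walls to a finite cover of $M_0$. We show that the only obstruction lies along lines: each type of edge must occur equally often at the two ends of its geodesic. This obstruction cancels once we add mirror images of the system and finitely many auxiliary systems. We then build the cover one stratum at a time, matching finite covers as in gluing arguments of Agol \cite{A}.

\subsection*{Structure of the paper}
Section \ref{sec:prel} introduces fans, patterns and a convexity criterion. Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}.

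\section{Preliminaries}\label{sec:prel}

\subsection{Arithmetic lattices}
Put $m=n-1$. The group $\pi_1M_0$ is commensurable with $\mathrm O(q,\Z)$ for an isotropic rational quadratic form $q$ of signature $(n,1)$. Fix a neat finite-index subgroup $\G_0<\pi_1M_0$ contained in $\mathrm{SO}(q,\Q)$. We use two facts.
\begin{itemize}
\item[(A1)] The stabiliser in $\G_0$ of a rational ideal point is a lattice of translations. The stabiliser of a rational subspace $\Pi\subset\Hb^n$ acts trivially on the normal space of $\Pi$. It is a lattice in $\Pi$, unless $\Pi$ is a line with rational endpoints.
\item[(A2)] Every geometrically finite subgroup $\Delta<\G_0$ is separable \cite{BHW} (see also \cite[Section 6.1]{KRS}). Hence every finite-index subgroup of $\Delta$ contains $\Delta\cap K$ for some finite-index normal subgroup $K$ of $\G_0$.
\end{itemize}

After rescaling $q$, we can choose rational coordinates $(x,s,h)\in\R^m\times\R\times\R$ with
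$$q=|x|^2-sh,\qquad |x|^2=\sum a_ix_i^2,\qquad a_i>0,\qquad \sum a_i=1,$$
such that the given cusp is at $e=(0,0,1)$ and $\gamma$ has direction $\one=(1,\dots,1)$. Indeed, scale so that a rational vector along $\gamma$ has norm $1$, and take an orthogonal basis in which none of its coordinates vanishes. We write $\bar x=\sum a_ix_i$.

In the chart $s=1$, the coordinates $x$ and $\hgt=\sqrt{h-|x|^2}$ give the upper half-space model. A subspace is \emph{vertical} if it passes through $e$.

\subsection{Fans}
Let $v_1,\dots,v_r$ be a rational basis of a positive definite subspace $N$, and let $w_1,\dots,w_r\in N$ be the dual basis. For $S\subset\{1,\dots,r\}$ put
$$C_S=N^\perp+\mathrm{cone}\big(\{v_i\}_{i\in S}\cup\{-w_i\}_{i\notin S}\big).$$
These $2^r$ cones subdivide $\R^{n+1}$, because each point of $N$ is the sum of its orthogonal projections to a convex cone and to the polar cone \cite{Mor}. Co-orient the wall between $C_S$ and $C_{S\cup\{i\}}$ towards the latter. We call the induced subdivision of $\Hb^n$ a \emph{fan}. Its \emph{order} is $r$ and its \emph{axis} is $\Hb^n\cap N^\perp$.

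A \emph{flip} of a fan is obtained by changing the signs of some $v_i$. It has the same axis and the same hyperplanes. Near any point of $\overline{\Hb^n}$, a fan agrees with a fan whose axis passes through that point, which we call a \emph{local fan} of it. We record that:
\begin{itemize}
\item[$(*)$] Flipping $v_i$ moves the local fans along the half-spaces $N^\perp+\R_+v_i$ and $N^\perp-\R_+w_i$ to the opposite half-spaces, without changing them.
\end{itemize}

Let $H$ be a hyperplane with non-null normal $v$, and let $P_v$ be the orthogonal projection to $\R v$. The \emph{bending matrix} of $H$ is $B_H(\lambda)=1+(\lambda-1)P_v$. A path that crosses a co-oriented wall in $H$ picks up the factor $B_H(\lambda)^{\pm1}$, according to its direction.

\begin{lemma}\label{lem:fan}
Let $U$ be a subspace containing a non-zero vector with $q\leq0$. Suppose that $\R^{n+1}$ is subdivided into $2^r$ rational cones $U+\mathrm{cone}(p_1^\pm,\dots,p_r^\pm)$, with walls co-oriented from $-$ to $+$. This subdivision is a fan if and only if the walls have non-null normals and, for all $\lambda$, the bending matrices multiply to $1$ around each face of codimension $2$.
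\end{lemma}

\begin{proof}
In a fan, the product along a path from $C_\varnothing$ to $C_S$ is $1+(\lambda-1)P_S$, where $P_S$ is the projection to the span of $\{v_i\}_{i\in S}$. So the condition is necessary.

Conversely, let $v_{i,S}$ be the normal of the wall between the cones labelled $S$ and $S\cup\{i\}$. The coefficient of $\lambda^2$ in the relation around a face gives
$$P_{v_{i,S}}P_{v_{j,S\cup\{i\}}}=P_{v_{j,S}}P_{v_{i,S\cup\{j\}}}.$$
The two sides have images in distinct lines, so both vanish. By induction, $v_{j,S}$ spans the same line as the component of $v_j:=v_{j,\varnothing}$ orthogonal to $\{v_i\}_{i\in S}$. Thus $U^\perp$ has an orthogonal basis of non-null vectors. So $U$ is non-degenerate and $U^\perp$ is positive definite. Finally, $p_i^+$ is orthogonal to $v_{j,\{i\}}$ for all $j\neq i$, so it is a multiple of $v_i$ modulo $U$.
\end{proof}

\subsection{Patterns}\label{sec:patterns}
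A \emph{pattern} $\pi$ on an open subset of $\Hb^n$ is a locally finite system of co-oriented walls that agrees near each point $x$ with a fan $\pi(x)$ whose axis contains $x$.

Suppose that the open set is simply connected, and fix a base chamber $C_0$. Let $g_C(\lambda)$ be the product of the bending matrices along a path from $C_0$ to the chamber $C$. For $\lambda>0$, the map equal to $g_C(\lambda)$ on the cone over each $C$ is a local homeomorphism. We call it the \emph{developing map} of $\pi$. If $\pi$ is invariant under a group of isometries, this map is equivariant for
$$\rho_\lambda(g)=g_{gC_0}(\lambda)\,g .$$
The entries of $\rho_\lambda(g)$ are Laurent polynomials in $\lambda$, and $\rho_1$ is the inclusion. In the developed coordinates, $q$ changes across a wall by a multiple of the square of an equation of the wall. So $q$ becomes a $C^1$ piecewise quadratic function.

Let $\Lambda$ be a rational lattice of translations at an ideal point. A pattern is \emph{periodic} if it is invariant under a finite-index subgroup of $\Lambda$. A fan is \emph{admissible} if each of its local fans with vertical axis consists of mutually orthogonal hyperplanes. Flips and local fans of an admissible fan are admissible. We need two ways to make a fan periodic.

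\subsubsection*{The pattern $\pi_c$}
Let $c$ be admissible. Outside a Euclidean ball of the upper half-space, $c$ consists of mutually orthogonal vertical hyperplanes. Take a sublattice of $\Lambda$ with a very long orthogonal basis containing normals to these hyperplanes. Their translates form an orthogonal grid, and we modify the grid in each translate of the ball as $c$ prescribes. This gives a periodic pattern $\pi_c$ on $\Hb^n$. Its fans are $\Lambda$-translates of local fans of $c$, and those of maximal order are translates of $c$.

\subsubsection*{The net of $c$}
Let $c$ be any fan with vertical axis. View its $v_i$ and $w_i$ as vectors of $\R^m$, and replace them by positive multiples in $\Lambda$. Let $\gamma_i\colon\R\to\R^m$ be the polygonal path from $0$ whose unit steps are alternately $v_i$ and $w_i$. Near each point of $\Z^r$, the map $(t_i)\mapsto\sum\gamma_i(t_i)$ sends the orthants to the chambers of a flip of $c$. Being periodic, it is a homeomorphism onto the span of the $v_i$.

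The image of the cubical tiling, extended parallel to the axis, is a periodic pattern with vertical walls: the \emph{net} of $c$. Its fans are $\Lambda$-translates of local fans of flips of $c$, and those of maximal order are translates of flips of $c$. The matrices $g_C$ are periodic, so bending along a net does not change the holonomy of its periods.

\subsubsection*{Families}
A \emph{family} is a finite $\Lambda$-invariant set of periodic patterns with $\Lambda$-invariant positive rational weights. Let $N(c,x)$ be the total weight of the members with $\pi(x)=c$. We evaluate it only at \emph{generic} points $x$ of the axis of $c$, those lying on no hyperplane in use that does not contain the axis.

For the family of $\Lambda$-translates of a net, $N(c,x)$ is invariant under flips of $c$. Indeed, moving a face by one step along $\gamma_i$ translates it by an element of $\Lambda$ and flips its fan.

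\begin{lemma}\label{lem:jump}
Let $c$ be a fan of order $r$, and let $O$ be a connected open subset of its axis. Suppose that, at the points of $O$, the function $N$ is invariant under flips of fans of order $r+1$. Then $N(c,\cdot)$ is constant on the generic points of $O$.
\end{lemma}

\begin{proof}
Cross a hyperplane at a point $x\in O$ that is otherwise generic. The only members contributing to the jump of $N(c,\cdot)$ are those for which $\pi(x)$ has order $r+1$ and has $c$ as a local fan. By $(*)$, their contributions cancel in pairs of flips.
\end{proof}

\subsection{A convexity criterion}
The following argument goes back to Koszul \cite{Ko}; see also \cite{CLT}. We include it because our functions are only $C^1$.

\begin{lemma}\label{lem:convex}
Let $\mathcal C$ be the cone over a simply connected projective manifold. Let $\psi\colon\mathcal C\to\R$ be $C^1$ and piecewise smooth, with $\psi(ty)=\psi(y)-\log t$. Suppose that its Hessian is positive definite and defines a complete metric. Then the developing map is injective, and its image is a properly convex cone.
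\end{lemma}

\begin{proof}
An affine segment parametrised by $[0,1]$ has length at most $\int(1+\psi'')=1+\psi'(1)-\psi'(0)$. Take two segments $\alpha_0,\alpha_1$ with a common origin. The segment from $\alpha_0(t)$ to $\alpha_1(t)$ exists for small $t$. As long as it exists its length is uniformly bounded, since $d\psi$ is bounded along $\alpha_0$ and $\alpha_1$. By completeness it exists up to $t=1$. Hence any two points are joined by a segment, and the developing map is injective with convex image.

Homogeneity and the Cauchy--Schwarz inequality give $\psi''\geq(\psi')^2$ along segments. No strictly convex function on $\R$ satisfies this, so the image contains no line.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

In Sections \ref{sec:layer} and \ref{sec:R} we build a periodic pattern $\Rc$ below a horosphere and compute its holonomy. In Section \ref{sec:balance} we include it in a family that is balanced along lines. In Sections \ref{sec:lattice} to \ref{sec:M} we extend it to a finite cover of $M_0$. In Section \ref{sec:fill} we fill the cusps.

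\subsection{Two layers}\label{sec:layer}
Fix a rational number $\tau\in(1,2)$ outside $\Z a_1+\dots+\Z a_m$. For $(x,z)\in\R^m\times\R$, put $t=\bar x-\tau$ and
\begin{equation}\label{eq:def}
\begin{aligned}
\alpha&=\min(z-t,0),&\beta'&=\max(z-t,0),\\
\alpha'&=\min(z+t,0),&\beta&=\max(z+t,0),\qquad u_i=x_i+\alpha-\beta .
\end{aligned}
\end{equation}
Then
\begin{equation}\label{eq:rel}
\bar u-\tau=\tfrac12(\alpha+\alpha'-\beta-\beta')=-\tfrac12\big(|z-t|+|z+t|\big).
\end{equation}
The hypersurfaces $z=\pm t$ and $u_i\in\Z$ cut $\R^m\times\R$ into \emph{cells}. On a cell, write $u_i=k_i+\omega_i$ with $k_i\in\Z$ and $0\leq\omega_i\leq1$. All these functions are affine there, and one member of each of the pairs $(\alpha,\beta')$ and $(\alpha',\beta)$ vanishes identically. We call $\{z\leq-|t|\}$ the \emph{top}, $\{z\geq|t|\}$ the \emph{bottom}, and the two halves of $\{|z|\leq|t|\}$ the \emph{sides}. Set
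$$Q=\sum a_i(\omega_i^2-\omega_i)-\alpha\alpha'-\beta\beta'+z,\qquad\Psi(x,z)=(x,\,1,\,|x|^2-Q),$$
so that $q\circ\Psi=Q$.

\begin{lemma}\label{lem:Psi}
The map $\Psi$ is affine on each cell. It sends $\{z<\frac12,\ Q<0\}$ homeomorphically onto $\Hb^n$, and it is a local homeomorphism wherever $z<\frac12$ and $Q\leq0$.
\end{lemma}

\begin{proof}
By \eqref{eq:rel}, the quadratic part of $|x|^2=|u-(\alpha-\beta)\one|^2$ on a cell is that of $|\omega|^2-(\alpha-\beta)(\alpha'-\beta')$. Since $(\alpha-\beta)(\alpha'-\beta')=\alpha\alpha'+\beta\beta'$, this is the quadratic part of $Q$. So $\Psi$ is affine.

Now fix $x$. On the sides, $\partial_zQ=1$ and $Q\geq z-\frac14$. On the top, $Q\leq z$ and $\partial_zQ=2(\bar\omega-z)=2(\tau-\bar k)$. This is non-negative, and non-zero by the choice of $\tau$. On the bottom, $\partial_zQ=2\kappa$ with $\kappa=1-\bar\omega-z=1+\bar k-\tau\neq0$, and
$$Q\geq\bar\omega^2-\bar\omega-z^2+z=\kappa(\kappa-1+2z).$$
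Hence $Q>0$ at $z=\frac12$, and $\partial_zQ>0$ wherever $z\leq\frac12$ and $Q\leq0$. Since $Q\to-\infty$ as $z\to-\infty$, the lemma follows.
\end{proof}

Let $\delta=\lambda-1$ and $\delta^*=\lambda^{-1}-1$, so that $\delta\delta^*=-\delta-\delta^*$. Define a continuous map $D_\lambda=(y_1,\dots,y_m,\zeta,\zeta')$, affine on cells, by
$$y_i=\lambda^{k_i}(1+\omega_i\delta),\qquad\zeta=1+\alpha\delta+\beta\delta^*,\qquad\zeta'=1+\alpha'\delta+\beta'\delta^* .$$
The \emph{index} $d$ of a cell is $\sum k_i$ minus the number of functions among $\beta,\beta'$ that do not vanish on it. We co-orient the walls in the direction in which the index increases.

\begin{proposition}\label{prop:layer}
The images of the cells form a pattern $\Lc$ on $\Hb^n$, which agrees with a fan near each ideal point other than $e$. Its fans are admissible. For $\lambda\neq1$, its developing map is $D_\lambda\circ\Psi^{-1}$, up to a linear isomorphism.
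\end{proposition}

\begin{proof}
Give the target of $D_\lambda$ the bilinear form $\langle\ ,\ \rangle$ with quadratic form $\sum a_iy_i^2-\zeta\zeta'$. Let $p,\tilde p$ be points of the same cell, and expand $\langle D_\lambda(p),D_{1/\lambda}(\tilde p)\rangle$. There are no terms in $1$, $\delta^2$ or $\delta^{*2}$. By \eqref{eq:rel}, the coefficients of $\delta$ and $\delta^*$ both equal $\tau-\bar k-\frac12(\beta+\beta'+\tilde\beta+\tilde\beta')$. The coefficient of $\delta\delta^*$ is
$$\sum a_i\omega_i\tilde\omega_i-\tfrac12(\alpha\tilde\alpha'+\alpha'\tilde\alpha+\beta\tilde\beta'+\beta'\tilde\beta).$$
So the result is $\delta\delta^*$ times a symmetric bi-affine function, which equals $Q$ on the diagonal. Let $G_C(\lambda)$ be the linear map extending $D_\lambda\circ\Psi^{-1}$ from the cell $C$. We have shown that
\begin{equation}\label{eq:para}
\langle G_C(\lambda)v,\,G_C(1/\lambda)v'\rangle=\delta\delta^*\,q(v,v').
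\end{equation}

By \eqref{eq:para}, $\det G_C$ is a monomial times $(\lambda-1)^{m+2}$. The degrees of the rows show that it involves only powers of $\lambda$ between $d$ and $d+m+2$. Hence it is a non-zero constant times $\lambda^d(\lambda-1)^{m+2}$.

Let $C'$ be the cell across a wall of $C$ in the positive direction, and let $v$ be the normal of the wall. The map $G_C^{-1}G_{C'}$ fixes the wall pointwise. By \eqref{eq:para}, it moves every vector by a multiple of $v$, and its determinant $\chi(\lambda)$ satisfies $\chi(\lambda)\chi(1/\lambda)=1$. So $\chi(\lambda)=\pm\lambda$. In particular $v$ is not null, and $G_C^{-1}G_{C'}=1+(\chi-1)P_v$. As $\lambda\to1$, on every cell, the functions $(y_i-\zeta)/\delta$ and $\zeta$ converge to $x_i$ and $s$. Since $v\notin\R e$, this forces $\chi(1)=1$. Thus $G_C^{-1}G_{C'}$ is the bending matrix of the wall.

The $m+2$ conditions $z=\pm t$ and $u_i\in\Z$ never hold all at once. Near any point, we can therefore use \eqref{eq:rel} to eliminate a function whose condition fails, and take the others as coordinates. The cells are then the orthants of a coordinate system. Lemmas \ref{lem:fan} and \ref{lem:Psi} show that we have a fan, at interior and ideal points alike.

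Finally, the only vertical walls are the walls $u_i\in\Z$ in the two sides. There $u=x$ or $u=x-2t\one$. The second formula is a Euclidean reflection, so in each side the walls form an orthogonal grid. This gives admissibility.
\end{proof}

The \emph{reversed layer} $\Lc^*$ is defined by exchanging $\min$ and $\max$ in \eqref{eq:def}, and keeping the formulas for $Q$, $\Psi$ and $D_\lambda$. The substitution $(x,\tau,\lambda)\mapsto(-x,-\tau,1/\lambda)$ exchanges the two constructions, and we did not use that $\tau\in(1,2)$. So Lemma \ref{lem:Psi} and Proposition \ref{prop:layer} hold for $\Lc^*$ too. It has the same two grids as $\Lc$, on the opposite sides.

\subsection{A translation that becomes a rotation}\label{sec:R}
Both layers are invariant under $\Lambda'=\{k\in\Z^m:\bar k=0\}$. The holonomy of $k\in\Lambda'$ multiplies each $y_i$ by $\lambda^{k_i}$ and fixes $\zeta$ and $\zeta'$.

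Put $f=\lambda-\lambda^{-1}$. On the side where $u=x$ we have $\zeta=1$ and $\zeta'=1-z\delta\delta^*+ft$. On the other side, $\zeta'=1$ and $\zeta=1-z\delta\delta^*-ft$. Each grid is invariant under translation by $\one$, and the respective holonomies are
$$(y,\zeta,\zeta')\mapsto(\lambda y,\ \zeta,\ \zeta'+f\zeta)\qquad\text{and}\qquad(y,\zeta,\zeta')\mapsto(\lambda^{-1}y,\ \zeta-f\zeta',\ \zeta').$$

Points with $\hgt<1$ and $|t|\geq1$ lie in the sides. So we can define a pattern $\Rc$ on $\{\hgt<1\}$ by using $\Lc$ for $-2<t<2$, using $\Lc^*+3\cdot\one$ for $1<t<5$, and repeating with period $\mu=6\cdot\one$. It is invariant under the lattice $\Lambda'\oplus\Z\mu$.

The holonomy of $\mu$ is the cube of the first map above, followed by the cube of the second. It fixes $y$. With $b=3f$, it acts on $(\zeta,\zeta')$ by a matrix $J$ of determinant $1$ and trace $2-b^2$, which preserves
$$Z=\zeta^2+b\,\zeta\zeta'+\zeta'^2 .$$
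For $\lambda>1$ close to $1$, the holonomy of $\mu$ is thus a projective rotation of angle $\varphi(\lambda)$, where
\begin{equation}\label{eq:angle}
2\sin(\varphi/2)=3(\lambda-\lambda^{-1}).
\end{equation}

As base chamber we take the cell $k=0$ of the side $u=x$. Its map $T_\lambda=G_C(\lambda)$ is given by
\begin{equation}\label{eq:T}
y_i=s+\delta x_i,\qquad\zeta=s,\qquad\zeta'=(1-f\tau)s+2\delta\bar x+\delta\delta^*h .
\end{equation}

\subsection{Balancing along lines}\label{sec:balance}
A family at $e$ is \emph{balanced} if, for every fan $c$ whose axis is a non-vertical line, $N(c,\cdot)$ has the same value near the two ends of that line. Let $W\cong(\Z/2)^m$ be the group of sign changes of the coordinates $x_i$.

\begin{proposition}\label{prop:balance}
There is a balanced $\Z^m$-invariant family $\Fc$ that consists of the images of $\Rc$ under $\Z^m\rtimes W$ and of patterns $\pi_c$ with $c$ admissible.
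\end{proposition}

\begin{proof}
An \emph{arrow} is a fan whose axis is a non-vertical line, together with an orientation of the line. Consider the $\Q$-vector space generated by arrows, modulo translations by $\Z^m$, where reversing an arrow changes its sign. For a pattern $\pi$, let $\partial\pi$ be the sum, modulo the periods of $\pi$, of the arrows given by its non-vertical edges at their ideal ends, each pointing towards that end. The $\Z^m$-translates of a weighted set of patterns form a balanced family exactly when the weighted sum of their classes $\partial\pi$ vanishes.

A \emph{vertex} is an admissible fan $c$ of order $n$. Then $\partial\pi_c$ is the sum of the non-vertical edges of $c$, pointing outwards. By $(*)$, the sum of $\partial\pi_c$ over all flips of $c$ is zero. So every element of the span of these classes is a non-negative combination of them. Write $\equiv$ for equality modulo this span, which is $W$-invariant. It suffices to prove that $\sum_{w\in W}w\,\partial\Rc\equiv0$. Note that $\partial\Rc=\partial\Lc+\partial\Lc^*$, the layers being taken modulo $\Lambda'$.

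The locus $z=t=0$, which we call the \emph{junction}, is the same for both layers. It lies inside $\Hb^n$ and is compact modulo $\Lambda'$. Through each of its vertices pass four lines $\ell_\alpha,\ell_{\beta'},\ell_{\alpha'},\ell_\beta$, along which only the indicated one of the four variables is non-zero.

For signs $\epsilon,\epsilon'$, consider the flip of the fan at this vertex whose edges on these lines have $\epsilon\alpha>0$, $\epsilon\beta'<0$, $\epsilon'\alpha'>0$ and $\epsilon'\beta<0$, the walls $u_i\in\Z$ being left unflipped. The choice $(-,-)$ occurs in $\Lc$, and $(+,+)$ occurs in $\Lc^*$. By $(*)$, the fans along $\ell_\alpha$ and $\ell_{\beta'}$ depend only on $\epsilon'$, and those along $\ell_{\alpha'}$ and $\ell_\beta$ only on $\epsilon$. Let $[\alpha]_{\epsilon'}$ be the sum, over the vertices of the junction modulo $\Lambda'$, of the arrows on $\ell_\alpha$ oriented by increasing $\alpha$. Define $[\beta']_{\epsilon'}$, $[\alpha']_\epsilon$ and $[\beta]_\epsilon$ in the same way.

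Sum the flips $(\epsilon,\epsilon')$ over the vertices of the junction. The edges inside the junction cancel, and we get
\begin{equation}\label{eq:square}
\epsilon\big([\alpha]_{\epsilon'}-[\beta']_{\epsilon'}\big)+\epsilon'\big([\alpha']_\epsilon-[\beta]_\epsilon\big)\equiv0 .
\end{equation}
Next, all the non-vertical edges of $\Lc$ with an ideal end lie in the closed bottom, which has finitely many faces modulo $\Lambda'$. Sum over the vertices of the closed bottom that are not on the junction. The edges between them cancel, and the edges that leave them towards a side are vertical. The same applies to $\Lc^*$, so
$$\partial\Lc\equiv[\beta]_-+[\beta']_-,\qquad\partial\Lc^*\equiv[\alpha]_++[\alpha']_+ .$$
Together with \eqref{eq:square} for $(\epsilon,\epsilon')=(-,+)$, this gives
$$\partial\Rc\equiv[\beta']_-+[\beta']_++[\alpha']_-+[\alpha']_+ .$$

The remaining arrows lie on lines $\ell_{\alpha'}$ and $\ell_{\beta'}$. On these, $u=x$ and $z=\pm t$. The formula for $Q$ shows that such a line is the intersection of $m-1$ hyperplanes $x_i\in\Z$ with a hemisphere centred at a point of $\Z^m$. Let $x_l$ be the remaining coordinate. The reflection in $x_l$ through the centre belongs to $\Z^m\rtimes W$, and its mirror is perpendicular to the line. So it reverses the line and preserves every fan with that axis. Hence each of these arrows cancels in the sum over $W$.
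\end{proof}

\subsection{Choosing a lattice}\label{sec:lattice}
Let $\Lambda=\Z^m\cap\G_0$; from now on, families at $e$ are only required to be $\Lambda$-invariant. Let $\Gc$ be the set of flips of the fans that occur in members of $\Fc$ at height at most $\frac12$. These fans are admissible and finite in number modulo $\Lambda$, and $\Gc$ contains their local fans. Let $\Hc$ be the set of their hyperplanes.

A \emph{flat} of a set of hyperplanes is a non-empty intersection of some of them; we include $\Hb^n$ itself. Choose $\varepsilon<\frac12$ so that every flat of $\Hc$ reaches a height greater than $\varepsilon$.

A \emph{stage} is a pair $(\Delta,\Ac)$, where $\Delta<\G_0$ is geometrically finite and $\Ac$ is a locally finite $\Delta$-invariant set of rational hyperplanes with finitely many orbits of flats. We start from the stage $(\Lambda,\Hc)$, and use the following terms.
\begin{itemize}
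\item The \emph{cores} are the $\Delta$-translates of the horoball $\{\hgt\geq\varepsilon\}$.
\item A flat is \emph{closed} if its ideal boundary lies in the limit set of $\Delta$.
\item An ideal point is \emph{isolated} if it is the whole intersection of the closures in $\overline{\Hb^n}$ of some hyperplanes of $\Ac$. Such a point is rational.
\end{itemize}

We enlarge a stage by a \emph{move}. A move has a \emph{centre}, which is a flat or an ideal point, and we let $D$ be its stabiliser in $\Delta$. The move uses a group $L>D$ and a closed $D$-invariant set $Y\subset\Hb^n$, meeting every flat, such that:
\begin{itemize}
\item[(a)] The cores, and the hyperplanes of $\Ac$ that do not contain the centre, lie in $Y$ at distance more than $1$ from its complement $Y^c$.
\item[(b)] $gY^c\cap Y^c=\varnothing$ for all $g\in\Delta\smallsetminus D$.
\item[(c)] The sets $\ell Y$, $\ell\in L/D$, are as far apart as we wish. If $H\in\Ac$ contains the centre, $\ell\in L$, and $\ell H$ comes within distance $1$ of $Y$, then $\ell H=H$.
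\end{itemize}

\subsubsection*{Flat moves}
Suppose that all parabolic points of $\Delta$ have rank $m$, and that all isolated points are parabolic. The centre is a flat $\Pi$ that is not closed, whose proper subflats are closed, and which is not a line with rational endpoints. Let $A$ be the intersection of $\Pi$ with the $r$-neighbourhood of the convex hull of the cores. Let $Y$ be the preimage of $A$ under the nearest-point projection to $\Pi$.

The quotient by $\Delta$ of the union of $\Hb^n$ and the domain of discontinuity is compact outside its cusps. So the ideal points of $\Pi$ outside the limit set form a compact set modulo $D$. None of them lies on a hyperplane that does not contain $\Pi$: such a point would be isolated, or would lie on a proper subflat. Hence none lies on another translate of $\Pi$. As $r\to\infty$, the set $Y^c$ shrinks to this set of ideal points, so (a) and (b) hold for large $r$.

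The quotient $A/D$ is compact outside cusps of full rank in $\Pi$. So $D$ is geometrically finite, and only finitely many double cosets of $D$ in $\mathrm{Stab}_{\G_0}(\Pi)$ move $A$ to within a given distance of itself. By (A1) and (A2), some finite-index subgroup $L>D$ of this stabiliser satisfies (c).

\subsubsection*{Cusp moves}
The centre is a rational ideal point $p$, which is either outside the limit set or parabolic of rank less than $m$. We assume that the hyperplanes of $\Ac$ through $p$ are finite in number and $D$-invariant. Put $p$ at infinity. Let $Y$ be a large Euclidean neighbourhood of an affine subspace of the boundary on which $D$ acts cocompactly. Then $Y^c$ is a standard neighbourhood of $p$ in the sense of \cite{Bo}, and (a) and (b) hold. Take $L=D\oplus kL_0$, where $L_0$ is a rational lattice of translations complementary to $D$, and $k$ is large and divisible enough. Then $L<\G_0$ and (c) holds.

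\begin{lemma}\label{lem:move}
After a move, $\Delta'=\langle\Delta,L\rangle$ is the amalgam $\Delta*_DL$, and $(\Delta',\Delta'\Ac)$ is a stage. The space $\Hb^n$ is tiled, in the pattern of the Bass--Serre tree, by the translates of
$$T=\Hb^n\smallsetminus\Delta Y^c\qquad\text{and}\qquad T'=\overline{\Hb^n\smallsetminus LY}.$$
Near $T$, the new set of hyperplanes agrees with $\Ac$. Near $T'$, it consists of the $L$-translates of the hyperplanes containing the centre. The cores are disjoint, and distinct orbits of flats remain distinct. The new parabolic points are conjugate to those of $L$, and the new isolated points to the centre.
\end{lemma}

\begin{proof}
Conditions (b) and (c) are the hypotheses of Klein--Maskit ping-pong. They give the amalgam and the tree of tiles. The tiles cover $\Hb^n$, since crossing a tile $T'$ takes a definite distance.

By (a) and (c), a hyperplane passes from $T$ to $T'$ only if it belongs to $\Ac$ and contains the centre. It goes on to $\ell T$ only if $\ell$ preserves it. This gives the description near each tile, and the statements about cores and orbits. The tiles met by a hyperplane form a subtree, and hyperplanes with disjoint subtrees are at distance at least $1$. By Helly's property for trees, hyperplanes with a common point in $\overline{\Hb^n}$ meet a common tile. This accounts for all the flats and isolated points.

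For geometric finiteness we argue as in the convex combination theorem \cite{BC}. Let $E$ be the convex hull of the cores. Let $E'$ be $\Pi$, or a horoball at $p$. Since $Y$ is large, $E\subset Y\cup E'$. Take two points of $\Delta'(E\cup E')$ and a translate of $E'$ that lies between them in the tree. By (c), their projections to it are far apart. So the geodesic joining the two points passes close to both projections, each of which is near a translate of $E$. The geodesic is therefore covered by segments each staying near one translate of $E$ or $E'$. Thus $\Delta'(E\cup E')$ is quasiconvex. Its quotient is compact outside the cusps of $\Delta$ and $L$, so $\Delta'$ is geometrically finite with no other cusps.
\end{proof}

\begin{lemma}\label{lem:terminate}
Finitely many moves lead from $(\Lambda,\Hc)$ to a stage whose group $\G$ has finite index in $\G_0$.
\end{lemma}

\begin{proof}
First make a cusp move at each orbit of isolated points of $\Hc$ other than $e$. From then on, all isolated points are parabolic. Then repeat the following step. Among the non-closed flats of least dimension, choose a flat $\Pi$ lying in the most hyperplanes.
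\begin{itemize}
\item If $\Pi$ is a line with rational endpoints, make a cusp move at each endpoint that is not yet in the limit set.
\item Otherwise make a flat move at $\Pi$, and then a cusp move at each new orbit of parabolic points of rank less than $m$.
\end{itemize}
After the step, $\Pi$ is closed and all parabolic points have rank $m$.

In these cusp moves, the hyperplanes through $p$ are exactly those containing $\Pi$. For the endpoint of a line, this is because it is not isolated. For a new parabolic point, it follows from (a). Write these hyperplanes as $\{\nu_j=0\}$, where the $\nu_j$ are rational linear forms on the Euclidean space normal to $\Pi$. Rescale each $\nu_j$ so that it is primitive in the lattice that they generate, and choose $L_0$ to project onto the dual lattice. Then a flat lying in an $L$-translate of each of these hyperplanes is an $L$-translate of $\Pi$.

So a step creates finitely many orbits of flats, each of larger dimension than $\Pi$, or of the same dimension and lying in fewer hyperplanes. The process therefore ends. At the end $\Hb^n$ is closed, so the group is a lattice.
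\end{proof}

\subsection{Choosing weights}
Put $\Hc_e=\Hc$. For the centre $p$ of a cusp move, let $\Hc_p$ be the set of $L$-translates of the hyperplanes through $p$. Families at $p$ are taken with respect to the lattice $L$.

No orbits of flats are ever identified. By (A1), it follows that a fan of $\G\Gc$ whose axis is a flat of $\Hc_e$ belongs to $\Gc$. Likewise, a fan of $\G\Gc$ whose axis is a flat of $\Hc_p$ is an $L$-translate of one whose hyperplanes were there before the move.

\begin{lemma}\label{lem:weights}
There are a $\G$-invariant function $\nu$ on fans, a family $\Fc_e$ made of the members of $\Fc$ and of patterns $\pi_c$, and families $\Fc_p$ made of nets, with the following property. In each of these families, $N(c,x)=\nu(c)$ for every fan $c$ of order at most $m$ whose axis is a flat of $\Hc_e$ (resp.\ $\Hc_p$), and every generic point $x$ of the axis. At $e$, we require this only for $\hgt(x)<\varepsilon$.
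\end{lemma}

\begin{proof}
All the fans in use will belong to $\G\Gc$, and we set $\nu=0$ on the others. Start with $\Fc_e=\Fc$ and $\Fc_p=\varnothing$, and use descending induction on the order $r=m,\dots,0$. Suppose that the property holds for orders greater than $r$, with $\nu$ invariant under flips.

Then $N(c,\cdot)$ is constant for each $c$ of order $r$. For $r=m$, this holds because $\Fc$ is balanced and no flat of dimension $0$ lies below height $\varepsilon$. For $r<m$ it follows from Lemma \ref{lem:jump}, since the part of a flat of dimension at least $2$ below height $\varepsilon$ is connected.

There are finitely many of these constants. Choose $\nu$ on the fans of $\G\Gc$ of order $r$ to be invariant under $\G$ and flips, and larger than all of them. At $e$, make up the difference by adding translates of the patterns $\pi_c$. At $p$, the function $N$ is invariant under flips, so we can make up the difference by adding translates of nets. Higher orders are not affected. For $r=0$ we are adding empty patterns.
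\end{proof}

We normalise so that all the families have total weight $1$.

\subsection{The cusped hyperbolic manifold}\label{sec:M}

\begin{proposition}\label{prop:M}
There are a finite-index subgroup $\G_1<\G_0$, an invariant collection of disjoint horoballs containing $\{\hgt\geq1\}$, and a $\G_1$-invariant pattern on their complement. Next to the horoball at $e$, this pattern is $\Rc$. Next to every other horoball, it is an isometric image of $\Rc$.
\end{proposition}

\begin{proof}
At each stage $(\Delta,\Ac)$ we construct a finite $\Delta$-set $P$, and an equivariant collection of patterns $(\pi_\iota)_{\iota\in P}$ on the complement of the translates of $\{\hgt\geq1\}$, such that:
\begin{itemize}
\item[(i)] Outside the cores, all the hyperplanes of the fans $\pi_\iota(x)$ belong to $\Ac$. At a generic point $x$ of the axis of $c$ outside the cores, the proportion of $\iota\in P$ with $\pi_\iota(x)=c$ is $\nu(c)$.
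\item[(ii)] On the core at $e$, each $\pi_\iota$ is a member of $\Fc_e$, and all the members occur.
\end{itemize}
At the first stage, $P$ is $\Fc_e$ with suitable multiplicities. Now consider a move.

\emph{The states.} Let $O$ be a component of $Y^c$. For a cusp move, $O=Y^c$. Only hyperplanes containing the centre meet $O$. So on $O$ each $\pi_\iota$ is a single fan whose axis passes through the centre, which we call its \emph{state}. If the centre is an isolated point of $\Hc$, the hyperplanes through it have no common flat, and we use instead that every member of $\Fc_e$ agrees with a fan near that point.

The proportion of each state is determined by $\nu$. Indeed, let $c$ be a fan whose axis passes through the centre, and let $x\in O$ be a generic point of the axis. Then $\nu(c)$ is the proportion of the state $c$, plus the proportions of the states of higher order whose local fan at $x$ is $c$. This triangular system determines the proportions. For a flat move we can take $x$ with the same normal component in every $O$, so the proportions do not depend on $O$. For a cusp move, (c) shows that each member of $\Fc_p$ is a single fan near $Y$. The same system applies, so these fans occur in the same proportions as the states.

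\emph{A cusp move.} Represent $\Fc_p$ by a finite $L$-set $P'$ of patterns. After repeating elements, we have $|P|=|P'|$. By (A2), there is a finite-index normal subgroup $K$ of $\G_0$ such that $K\cap\Delta$ acts trivially on $P$ and $K\cap L$ acts trivially on $P'$.

Replace $P$ and $P'$ by their products with $\G_0/K$. Both are now free $D/(D\cap K)$-sets. The group $D$ preserves the states, and each state occurs equally often in the two sets. So there is a $D$-equivariant bijection $P\to P'$ that preserves the states. It extends the action of $D$ on $P$ to an action of $L$, and makes $P$ a $\Delta*_DL$-set. Keep the old patterns on $T$, use those of $P'$ on $T'$, and extend equivariantly.

\emph{A flat move.} Choose $K$ with $K\cap\Delta$ acting trivially on $P$. Let $S$ be the multiset of states, of cardinality $|P|$, with the trivial action. Replace $P$ by $P\times\G_0/K$, and put $P'=S\times\G_0/K$.

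The manifold $\Pi/L$ is the union of $A/D$ and of the closures of the complementary regions. Over $A/D$ take the covering with fibre $P$. Over each region take the covering with fibre $P'$; the state is constant on each of its components. The components of $\partial A$ correspond to the components $O$ of $Y^c$. The stabiliser $D_O$ of $O$ preserves the states, by (A1). As before, $P$ and $P'$ are free $D_O/(D_O\cap K)$-sets in which each state occurs equally often. So we can glue the coverings along the boundary of $A/D$ in a way that preserves the states.

The result is a finite covering of $\Pi/L$. Its monodromy extends the action of $D$ on $P$ to $L$. Keep the old patterns on $T$. On the part of $T'$ that projects to a region, use the fan given by the state of the sheet. Then extend equivariantly.

\emph{Conclusion.} In both cases the patterns match along the boundaries of the tiles. Property (ii) is unaffected. Property (i) holds on each tile, by Lemmas \ref{lem:move} and \ref{lem:weights} and the $\G$-invariance of $\nu$.

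At the last stage, choose $\iota$ such that $\pi_\iota$ is $\Rc$ on the core at $e$, and let $\G_1$ be its stabiliser. Where $\pi_\iota$ is a translate of some $\pi_c$ on a core, it extends over the whole horoball. Next to each of the remaining horoballs it is an image of $\Rc$.
\end{proof}

We call the cusps of $M_1=\Hb^n/\G_1$ given by these horoballs \emph{special}. By (A2) we may shrink $\G_1$ so that, in the coordinates of $\Rc$, each special cusp group lies in $\Lambda'\oplus\Z\mu$. Its primitive element in the direction of $\mu$ is $d\mu$ for some integer $d\geq1$, which may depend on the cusp. This will be the filling curve. In each of the other cusps the pattern is empty, a net or an orthogonal grid, as announced in the introduction.

\subsection{Cone-manifold structures on the filling}\label{sec:fill}
The complement of the horoballs is simply connected. Bending along the pattern of Proposition \ref{prop:M} therefore gives projective structures on $M_1$ minus its special cusps, with holonomy $\rho_\lambda$. On the cone over this manifold, the function $\psi=-\frac12\log(-q)$ is $C^1$ in the new affine charts. Its Hessian is the product of the hyperbolic metric and a line.

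Fix a special cusp, and use the coordinates $(y,\zeta,\zeta')$ given by \eqref{eq:T}. By Section \ref{sec:R}, the holonomy of the cusp extends to $\R^m$ by
$$k+r\mu\ \longmapsto\ T_\lambda^{-1}\big(\mathrm{diag}(\lambda^{k_i})\oplus J^r\big)T_\lambda\qquad(\bar k=0,\ r\in\R),$$
where $J^r$ is the rotation of angle $r\varphi$. This group is obtained from the holonomy by taking principal logarithms. So it converges to the group of translations as $\lambda\to1$. It preserves the functions $G=\prod y_i^{2a_i}$ and $Z$, and hence
$$F_\lambda=\frac{G-\eta Z}{\delta^2},\qquad\text{where }\eta=\frac1{Z(1,1-f\tau)} .$$
In the chart $s=1$, formula \eqref{eq:T} gives
$$G=1+2\delta\bar x+\delta^2(2\bar x^2-|x|^2)+O(\delta^3),\qquad\eta Z=1+2\delta\bar x+\delta^2(2\bar x^2-h)+O(\delta^3).$$
Thus $F_\lambda\to-q$ smoothly on compact sets.

The level sets of $F_\lambda/G$ are orbits of the group, and they converge to horospheres. The developing map of the pattern converges to the identity. So, for $\lambda$ close to $1$, a collar of the torus $\{\hgt=\frac12\}$ is isomorphic to a collar of the boundary of a tube
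$$\{y_i>0,\ \eta Z\leq r_0G\},\qquad r_0<1,$$
in which the $(\zeta,\zeta')$-plane is replaced by a cone of angle $d\varphi$, taken modulo the cusp group. The core $\{\zeta=\zeta'=0\}$ of this tube is the quotient of an open $(n-2)$-simplex by $\Z^{n-2}$, a totally geodesic torus. We glue in such a tube at every special cusp. This gives a projective cone-manifold $X_\lambda$, which is the Dehn filling of $M_1$ along the curves $d\mu$. Its cone angles are the numbers $d\varphi(\lambda)$.

\begin{lemma}\label{lem:orb}
If $\lambda>1$ is close enough to $1$ and all the cone angles are submultiples of $2\pi$, then $X_\lambda$ is a convex projective orbifold.
\end{lemma}

\begin{proof}
On the cone over a tube put $\psi'=-\frac12\log F_\lambda$. This is the composition of $(\sqrt G,\zeta,\zeta')$ with a strictly convex function on a Lorentz cone, which decreases in the first variable. The function $\sqrt G$ is concave, and its Hessian vanishes only in the radial direction of the variable $y$. So the Hessian of $\psi'$ is positive definite.

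On the collar, both $\psi$ and $\psi'$ converge in $C^1$ to $-\frac12\log(-q)$ as $\lambda\to1$, and their Hessians converge uniformly. Join them with a cut-off function of $F_\lambda/G$. For $\lambda$ close to $1$, the result is a $C^1$ function on the cone over $X_\lambda$, with the required homogeneity and with positive definite Hessian. Outside a compact subset of $X_\lambda$ it equals $\psi$, so its Hessian metric is complete. A projective orbifold is good, and Lemma \ref{lem:convex} applies to its universal cover.
\end{proof}

We can now conclude. Let $j$ be a large common multiple of the integers $d$, and let $\lambda_1$ satisfy $\varphi(\lambda_1)=2\pi/j$. By Lemma \ref{lem:orb}, $X_{\lambda_1}$ is a convex projective orbifold. By Selberg's lemma it has a finite manifold cover $X$. Let $\Sigma\subset X$ be the preimage of the core tori. Then $M=X\smallsetminus\Sigma$ is a finite cover of $M_1$, and every filling curve of $M$ is $j\mu$ in the coordinates of its cusp. This proves items (1) and (2).

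For $\lambda\in(1,\lambda_1]$, the structure of $X_\lambda$ lifts to a cone-manifold structure $\sigma_\theta$ on $X$, with cone angle $\theta=j\varphi(\lambda)$ along all of $\Sigma$. By \eqref{eq:angle}, $\lambda$ is an analytic function of $\theta\in[0,2\pi]$. The holonomy $\rho_\lambda$ is analytic in $\lambda$, and we recover the hyperbolic structure at $\lambda=1$. This proves item (3).

Finally, if $\theta=2\pi/k$ then $\varphi=2\pi/(jk)$. So Lemma \ref{lem:orb} applies to $X_\lambda$, and $(X,\sigma_\theta)$ is an orbifold cover of it. This proves item (4), and Theorem \ref{thm:main} follows.

\begin{thebibliography}{BHW}
\bibitem[A]{A} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem[AKV]{AKV} A. Akhmetshin, I. Krichever and Yu. Volvovski, \emph{Discrete analogues of the Darboux--Egorov metrics}, Proc. Steklov Inst. Math. 225 (1999).
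\bibitem[BC]{BC} M. Baker and D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).
\bibitem[BM]{BM} S. Ballas and L. Marquis, \emph{Properly convex bending of hyperbolic manifolds}, arXiv:1609.03046.
\bibitem[BS]{BS} A. Bart and K. Scannell, \emph{A note on stamping}, Geom. Dedicata 126 (2007).
\bibitem[BHW]{BHW} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).
\bibitem[B]{B} M. Bobb, \emph{Convex projective manifolds with a cusp of any non-diagonalizable type}, arXiv:1808.02779.
\bibitem[Bo]{Bo} B. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993).
\bibitem[CLM]{CLM} S. Choi, G.-S. Lee and L. Marquis, \emph{Convex projective generalized Dehn filling}, arXiv:1611.02505.
\bibitem[CLT]{CLT} D. Cooper, D. Long and S. Tillmann, \emph{Deforming convex projective manifolds}, arXiv:1511.06206.
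\bibitem[GR]{GR} H. Garland and M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups}, Ann. of Math. 92 (1970).
\bibitem[JM]{JM} D. Johnson and J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.
\bibitem[K]{K} M. Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. 11 (2007).
\bibitem[KRS]{KRS} A. Kolpakov, A. Reid and L. Slavich, \emph{Embedding arithmetic hyperbolic manifolds}, arXiv:1703.10561.
\bibitem[Ko]{Ko} J.-L. Koszul, \emph{D\'eformations de connexions localement plates}, Ann. Inst. Fourier 18 (1968).
\bibitem[LMR]{LMR} G.-S. Lee, L. Marquis and S. Riolo, \emph{A small closed convex projective 4-manifold via Dehn filling}, arXiv:1910.11649.
\bibitem[Mo]{Mo} C. Monroe, \emph{Branched bending in finite-volume hyperbolic manifolds}, arXiv:2604.22004.
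\bibitem[Mor]{Mor} J.-J. Moreau, \emph{D\'ecomposition orthogonale d'un espace hilbertien selon deux c\^ones mutuellement polaires}, C. R. Acad. Sci. Paris 255 (1962).
\bibitem[P]{P} M. Prokhorov, \emph{Absence of discrete groups of reflections with a noncompact fundamental polyhedron of finite volume in a Lobachevskii space of high dimension}, Izv. Akad. Nauk SSSR Ser. Mat. 50 (1986).
\end{thebibliography}

\end{document}
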